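\documentclass{amsart}
\usepackage{amssymb,enumerate,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp mass threshold for NLS of derivative type]{Sharp mass threshold and minimal mass blow-up for nonlinear Schr\"odinger equations of derivative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

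\begin{abstract}
We study the mass critical equation
\[
i\del_tu+\del_x^2u+i|u|^2\del_xu+b|u|^4u=0,\quad (t,x)\in\R\times\R .
\]
For $b>-3/16$, Hayashi found a mass $M^*$ below which all $H^1(\R)$-solutions are global and bounded, and conjectured that it is sharp. We prove this conjecture for every $b>0$. More precisely, we determine all values of mass, momentum and energy for which some solution blows up in finite time. At the minimal mass $M^*$ we obtain the blow-up rate $|t|^{-2/3}$ for positive momentum, and the rate $|t|^{-1}$ for zero momentum and positive energy. For $-3/16<b<0$ we prove in contrast that every solution of mass $M^*$ is global, with no condition on the momentum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
This paper is concerned with the formation of singularities for the equation
\begin{equation}\label{eq:main}
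i\del_tu+\del_x^2u+i|u|^2\del_xu+b|u|^4u=0,\quad (t,x)\in\R\times\R,\ b\in\R.
\end{equation}
We regard $L^2(\R)$ as a real Hilbert space with $(f,g):=\re\int_\R f\overline g\,dx$. The flow preserves
\begin{align*}
\tag{Energy} E(u)&:=\frac12\|\del_xu\|_{L^2}^2-\frac14(i|u|^2\del_xu,u)-\frac b6\|u\|_{L^6}^6,\\
\tag{Mass} M(u)&:=\|u\|_{L^2}^2,\\
\tag{Momentum} P(u)&:=(i\del_xu,u),
\end{align*}
and \eqref{eq:main} reads $i\del_tu=E'(u)$. For $\Gamma=(\lambda,\theta,X)\in(0,\infty)\times\R^2$ we put
\[
T_\Gamma f(x):=\frac{e^{i\theta}}{\lambda^{1/2}}f\Big(\frac{x-X}{\lambda}\Big).
\]
The operator $T_\Gamma$ multiplies $M$, $P$, $E$ by $1$, $\lambda^{-1}$, $\lambda^{-2}$ respectively. If $u(t)$ solves \eqref{eq:main}, so do $T_\Gamma u(\lambda^{-2}t)$ and $\overline{u(-t,-x)}$. Thus the equation is mass critical, but it has neither Galilean nor pseudo-conformal symmetry. For $b=0$ it is gauge equivalent to the completely integrable derivative nonlinear Schr\"odinger equation (DNLS).

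\subsection{Solitons and the mass condition}
Let $\gamma:=1+\frac{16}3b$ and assume $\gamma>0$, that is, $b>-3/16$. For $c^2<4\omega$ the equation has the soliton $e^{i\omega t}\phi_{\omega,c}(x-ct)$, where
\begin{gather*}
\phi_{\omega,c}(x)=\Phi_{\omega,c}(x)\exp\Big(\frac i2cx-\frac i4\int_0^x\Phi_{\omega,c}(y)^2dy\Big),\\
\Phi_{\omega,c}(x)^2=\frac{2(4\omega-c^2)}{\sqrt{c^2+\gamma(4\omega-c^2)}\cosh(\sqrt{4\omega-c^2}\,x)-c}.
\end{gather*}
Its mass is given by (see \cite[Proposition 2.2]{H21})
\begin{equation}\label{eq:mass}
M(\phi_{1,c})=\frac4{\sqrt\gamma}\arccos\frac{-c}{\sqrt{c^2+\gamma(4-c^2)}},\quad\text{so that}\quad \del_cM(\phi_{1,c})>0 .
\end{equation}
When $b>0$ there is a unique $c_0\in(0,2)$ such that $\phi:=\phi_{1,c_0}$ satisfies
\[
E(\phi)=P(\phi)=0;
\]
see \cite{O14} and \cite[Propositions 2.6 and 2.7]{H21}. We call $\phi$ the degenerate soliton, and set
\[
M^*:=M(\phi)\quad\text{if }b>0,\qquad M^*:=\frac{4\pi}{\gamma^{3/2}}\quad\text{if }-\frac3{16}<b\le0 .
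\]
Global existence for DNLS was proved for mass below $2\pi$ by N.~Hayashi and Ozawa \cite{HO92}, for mass below $4\pi$ by Wu \cite{Wu15}, and for mass $4\pi$ and negative momentum by Fukaya, M.~Hayashi and Inui \cite{FHI17}. M.~Hayashi extended the last two results to \eqref{eq:main} by means of potential well theory.

\begin{theorem}[{\cite[Theorems 1.4 and 1.7 (vi)]{H21}}]\label{thm:H}
Let $b>-3/16$ and $u_0\in H^1(\R)$.
\begin{enumerate}[\rm(i)]
\item If $M(u_0)<M^*$, or if $M(u_0)=M^*$ and $P(u_0)<0$, then the solution of \eqref{eq:main} with data $u_0$ is global and bounded in $H^1(\R)$.
\item If $b>0$, $M(u_0)=M^*$, $P(u_0)=0$ and $E(u_0)\le0$, then $u_0=T_\Gamma\phi$ for some $\Gamma$.
\end{enumerate}
\end{theorem}

Let $m^*$ be the supremum of those $m$ for which all $H^1(\R)$-solutions of mass less than $m$ are global and bounded. Theorem \ref{thm:H} gives $m^*\ge M^*$, and \cite[Conjecture 1.11]{H21} asserts that $m^*=M^*$.

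\subsection{Earlier work on the blow-up problem}
For $b=0$ the conjecture turned out to be false. Using complete integrability, Bahouri and Perelman \cite{BP22} proved that all $H^1(\R)$-solutions of DNLS are global and bounded; see also \cite{BLP23,HKNV}. For $b>0$ the closest results concern the dynamics near $\phi$. Orbital instability of $\phi$ was shown by Ning \cite{N20} for small $b>0$, and by Fukaya and Hayashi \cite{FH22} for all $b>0$. Kim \cite{K23} showed that solutions with mass slightly above $M^*$ and nonpositive energy and momentum stay near $\phi$ modulo the symmetries $T_\Gamma$, and recorded the existence of blow-up solutions as an open question. Blow-up is known in the presence of a Dirichlet boundary \cite{Tan04,Wu13}. On the line, to our knowledge, no unbounded $H^1(\R)$-solution of \eqref{eq:main} was known for any $b$.

For the mass critical NLS, blow-up solutions of minimal mass come from the pseudo-conformal symmetry, and they were classified by Merle \cite{M93}. In the absence of this symmetry, such solutions have been constructed for inhomogeneous and double power NLS \cite{RS11,LMR16}, the half-wave equation \cite{KLR13}, the critical generalized KdV equation \cite{MMR15}, and the modified Benjamin--Ono equation \cite{MP17}.

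\subsection{Main results}
Our first result completes Theorem \ref{thm:H} to a necessary and sufficient condition when the quintic term is focusing.

\begin{theorem}\label{thm:sharp}
Let $b>0$, $m>0$ and $p,e\in\R$. There exists an $H^1(\R)$-solution $u$ of \eqref{eq:main} which blows up in finite time and satisfies
\[
M(u)=m,\quad P(u)=p,\quad E(u)=e
\]
if and only if one of the following holds\textup{:}
\begin{enumerate}[\rm(i)]
\item $m>M^*$\textup{;}
\item $m=M^*$ and $p>0$\textup{;}
\item $m=M^*$, $p=0$ and $e>0$.
\end{enumerate}
In all other cases every solution with these conserved quantities is global and bounded in $H^1(\R)$. In particular, $m^*=M^*$ for every $b>0$.
\end{theorem}

We deduce this from the following construction, in which $\kappa=\kappa(b)>0$ is the constant defined in Lemma \ref{lem:L}.

\begin{theorem}\label{thm:blowup}
Let $b>0$. Let $E_0,P_0\in\R$ satisfy either $P_0>0$, or $P_0=0$ and $E_0>0$. Let $z_0\in C_c^\infty(\R\setminus\{0\})$, possibly $z_0=0$. Then there exist $t_0<0$, a solution $u\in C([t_0,0),H^1(\R))$ of \eqref{eq:main}, and continuous parameters $\Gamma(t)=(\lambda(t),\theta(t),X(t))$ such that
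\begin{equation}\label{eq:values}
M(u)=M^*+M(z_0),\quad P(u)=P_0+P(z_0),\quad E(u)=E_0+E(z_0),
\end{equation}
and, as $t\uparrow0$,
\begin{equation}\label{eq:conv}
T_{\Gamma(t)}^{-1}\big(u(t)-z_0\big)\to\phi\ \text{ in }H^1(\R),\qquad \|\del_xu(t)\|_{L^2}\sim\frac{\|\phi'\|_{L^2}}{\lambda(t)} .
\end{equation}
Moreover, the parameters behave as follows\textup{:}
\begin{enumerate}[\rm(i)]
\item If $P_0>0$, then $\displaystyle\lambda(t)\sim\Big(\frac{9c_0P_0}{4\kappa}\Big)^{1/3}|t|^{2/3}$ and $X(t)\to0$.
\item If $P_0=0$, then $\displaystyle\lambda(t)\sim\sqrt{\frac{2E_0}\kappa}\,|t|$ and $\displaystyle X(t)\sim c_0\sqrt{\frac\kappa{2E_0}}\,\log\frac1{|t|}$.
\end{enumerate}
\end{theorem}

Here $f\sim g$ means $f/g\to1$. With $z_0=0$ we obtain two kinds of minimal mass blow-up. The first takes place at a point, while in the second the soliton escapes to infinity. The functions $T_{\Gamma(t)}^{-1}u(t)$ are themselves initial data of blow-up solutions, so we also obtain a stronger form of the instability proved in \cite{N20,FH22}.

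\begin{corollary}
Let $b>0$. Every neighborhood of $\phi$ in $H^1(\R)$ contains initial data of mass $M^*$ whose solution blows up in finite time.
\end{corollary}

\begin{remark}
The energy is arbitrary in cases (i) and (ii) of Theorem \ref{thm:sharp}. Hence blow-up does occur among the negative energy data proposed as candidates in \cite[(1.21)]{H21}. We do not prove that all of these data blow up, nor do we study uniqueness or stability of the solutions in Theorem \ref{thm:blowup}.
\end{remark}

When the quintic term is defocusing the threshold behaves differently. Here we remove the momentum condition from the global existence statement of Theorem \ref{thm:H} (i).

\begin{theorem}\label{thm:global}
Let $-3/16<b<0$, and let $u_0\in H^1(\R)$ satisfy $M(u_0)\le M^*$. Then the solution $u$ of \eqref{eq:main} with $u(0)=u_0$ is global, and there is $C=C(b,u_0)$ such that
\[
\|u(t)\|_{H^1}\le Ce^{C|t|}\quad\text{for all }t\in\R .
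\]
\end{theorem}

\begin{remark}
Together with \cite{BP22}, these theorems show that for $b>-3/16$ a finite time blow-up solution of mass $M^*$ exists if and only if $b>0$. Whether $m^*=M^*$ for $-3/16<b<0$ remains open.
\end{remark}

The proof of Theorem \ref{thm:blowup} follows a known scheme. We solve backward from a sequence of times and pass to the limit, as in Merle \cite{M90}, and we use a modulated profile with an energy estimate, as in Rapha\"el and Szeftel \cite{RS11}. Profiles of arbitrarily high order appear in \cite{LMR16}. The addition of a regular part that is flat at the singularity goes back to Bourgain and Wang \cite{BW97}, who also use high order vanishing to absorb a fixed polynomial loss.

Two points are particular to \eqref{eq:main}. First, the profile is not explicit even at first order, and its construction meets two solvability conditions at each order. We show that both follow from the conservation laws if the speed and the contraction rate of the soliton are adjusted so as to give the prescribed energy and momentum. Second, the nonlinearity contains a derivative. We avoid a loss of derivatives by building the energy functional from $E$, $M$ and $P$ alone, with no virial correction.

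Theorem \ref{thm:global} rests on a different mechanism. If a solution of mass $M^*$ becomes large, only the fraction $\gamma<1$ of its mass can concentrate. The rest is spread out, but it must oscillate at the frequency of the concentrated part. The local conservation of momentum prevents this frequency from growing faster than exponentially.

\subsection{Organization of the paper}
Section \ref{sec:pre} collects what we need about the Cauchy problem and the linearized operator. The blow-up profile is constructed in Section \ref{sec:profile}. Theorems \ref{thm:blowup} and \ref{thm:sharp} are proved in Section \ref{sec:blowup}, and Theorem \ref{thm:global} in Section \ref{sec:global}.

\section{Local well-posedness and the linearized operator}\label{sec:pre}

\subsection{The Cauchy problem}
By a solution we always mean one given by the following theorem.

\begin{theorem}[\cite{HO94,Oz96}; see {\cite[Theorem 3.1]{H21}}]\label{thm:lwp}
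For $u_0\in H^1(\R)$ there is a unique maximal solution $u\in C(I,H^1)\cap L^4_{\rm loc}(I,W^{1,\infty})$ of \eqref{eq:main} with data $u_0$. It conserves $E$, $M$ and $P$, and $\|\del_xu(t)\|_{L^2}\to\infty$ at any finite endpoint of $I$.
\end{theorem}

We will need the weak continuity of the flow.

\begin{lemma}\label{lem:weak}
Let $I=[t_0,t_1]$, and let $\{u_n\}$ be solutions which are bounded in $C(I,H^1)$, with $u_n(t_0)\wto u_0$ in $H^1$. Then the solution $u$ with $u(t_0)=u_0$ exists on $I$, and $u_n(t)\wto u(t)$ in $H^1$ for every $t\in I$.
\end{lemma}

\begin{proof}
As in \cite{HO94,Oz96}, the function $\psi_n:=\exp(\frac i2\int_{-\infty}^x|u_n|^2dy)\,\del_xu_n$ satisfies
\[
i\del_t\psi_n+\del_x^2\psi_n=-\exp\Big(\frac i2\int_{-\infty}^x|u_n|^2dy\Big)\big(i\overline{u_n}(\del_xu_n)^2+b\,\del_x(|u_n|^4u_n)\big).
\]
The right-hand side is bounded in $L^\infty(I,L^1)$. By the Strichartz estimates \cite[Theorem 2.3.3]{C03}, $\del_xu_n$ is bounded in $L^4(I,L^\infty)$. Also $\del_tu_n$ is bounded in $L^\infty(I,H^{-1})$. Hence any subsequence has a further subsequence which converges locally uniformly on $I\times\R$, and weakly in $H^1$ for each $t$. Its limit $\tilde u\in L^\infty(I,H^1)\cap L^4(I,W^{1,\infty})$ solves \eqref{eq:main} in the sense of distributions, and $\tilde u(t_0)=u_0$. On compact subintervals of $I$ where $u$ exists, an integration by parts gives
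\[
\frac d{dt}\|u-\tilde u\|_{L^2}^2\le C\big(1+\|\del_xu\|_{L^\infty}+\|\del_x\tilde u\|_{L^\infty}\big)\|u-\tilde u\|_{L^2}^2 ,
\]
so that $u=\tilde u$ there. Since $\tilde u$ is bounded in $H^1$, the solution $u$ exists on all of $I$.
\end{proof}

\subsection{The linearized operator}
From here to the end of Section \ref{sec:blowup} we assume $b>0$. We set
\[
S:=E+\frac12M+\frac{c_0}2P,\qquad L:=S''(\phi),\qquad \Lambda f:=\frac12f+y\del_yf .
\]
Then $S'(\phi)=0$. We have $L=L_0+L_1$, where $L_0=-\del_y^2+ic_0\del_y+1$ has a strictly positive symbol, and $L_1$ is a real-linear first order operator with coefficients in the Schwartz space $\scS$. Scaling gives
\begin{equation}\label{eq:euler}
(E'(f),\Lambda f)=2E(f),\quad (if',\Lambda f)=\tfrac12P(f),\quad (f,\Lambda f)=0 .
\end{equation}
Differentiating the equation of $\phi_{\omega,c}$ along the scaling curve and in $c$, we find
\begin{equation}\label{eq:Lid}
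L\Lambda\phi=-2\phi-c_0i\phi',\qquad L\,\del_c\phi_{1,c}|_{c=c_0}=-i\phi' .
\end{equation}
The spectrum of $L$ was described by Fukaya and Hayashi.

\begin{proposition}[{\cite[Proposition 1.2]{FH22}}]\label{prop:FH}
The self-adjoint operator $L$ has kernel $\operatorname{span}\{i\phi,\phi'\}$ and exactly one negative eigenvalue, which is simple. If $\chi_-$ is a corresponding eigenfunction, there is $k_0>0$ such that $(Lf,f)\ge k_0\|f\|_{H^1}^2$ for all $f\in H^1$ orthogonal to $\chi_-$, $i\phi$ and $\phi'$.
\end{proposition}

Let $\cR f(y):=\overline{f(-y)}$ and $\scS_\pm:=\{f\in\scS:\cR f=\pm f\}$. These two spaces are orthogonal. They are preserved by $\Lambda$ and $i\del_y$, and exchanged by $i$ and $\del_y$. The functionals $E$, $M$, $P$ are invariant under $\cR$, and $\phi_{1,c}\in\scS_+$. Hence $L$ commutes with $\cR$, and $\ker L\subset\scS_-$.

\begin{lemma}\label{lem:L}
The following properties hold\textup{:}
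\begin{enumerate}[\rm(i)]
\item $L$ is a bijection of $\scS_+$. If $g\in\scS_-$ is orthogonal to $i\phi$ and $\phi'$, then $g\in L\scS_-$.
\item There is $B_0\in\scS_-$ with $LB_0=i\Lambda\phi$, and $\kappa:=(LB_0,B_0)>0$.
\item The functions $i\phi$, $\phi'$, $\Lambda\phi$ are linearly independent. There are $k_1,C>0$ such that every $\eps\in H^1$ orthogonal to them satisfies
\[
(L\eps,\eps)\ge k_1\|\eps\|_{H^1}^2-C(L\Lambda\phi,\eps)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $g\in\scS_\pm$ is orthogonal to $\ker L$, Proposition \ref{prop:FH} gives a unique $f\in H^2$ orthogonal to $\ker L$ with $Lf=g$. By uniqueness $\cR f=\pm f$. Elliptic regularity gives $f\in H^\infty$, and then $f=L_0^{-1}(g-L_1f)\in\scS$.

(ii) By \eqref{eq:euler} and $P(\phi)=0$, the function $i\Lambda\phi\in\scS_-$ is orthogonal to $i\phi$ and $\phi'$. So $B_0$ exists. From $S'(\phi)=0$ we obtain
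\[
(L\phi,\phi)=-2(L_0\phi,\phi)-2b\|\phi\|_{L^6}^6<0,
\]
so $\chi_-$ is not orthogonal to $\phi$. Simplicity gives $\cR\chi_-=\pm\chi_-$, and the sign must therefore be $+$. Thus $B_0\perp\chi_-$. Since $B_0\notin\ker L$, we have $\kappa>0$.

(iii) By \eqref{eq:euler} and \eqref{eq:Lid} we have $(L\Lambda\phi,\phi)=-2M^*\ne0$ and $(L\Lambda\phi,\Lambda\phi)=0$. The first identity gives $\Lambda\phi\notin\ker L$, and hence the linear independence. The second then gives $(\Lambda\phi,\chi_-)\neq0$. So we can write $\eps=f+a\Lambda\phi+g$, where $g\in\ker L$, $f$ is orthogonal to $\chi_-$ and $\ker L$, and $|a|\le C\|\eps\|_{L^2}$. Then
\[
k_0\|f\|_{H^1}^2\le(Lf,f)=(L\eps,\eps)-2a(L\Lambda\phi,\eps).
\]
The function $\eps$ is the $L^2$-orthogonal projection of $f$ onto $\{i\phi,\phi',\Lambda\phi\}^\perp$, so $\|\eps\|_{H^1}\le C\|f\|_{H^1}$. Young's inequality completes the proof.
\end{proof}

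\section{The blow-up profile}\label{sec:profile}

We fix $E_0$ and $P_0$ as in Theorem \ref{thm:blowup}. We look for an approximate solution of the form $T_{\Gamma(t)}W(\lambda(t))$, where
\[
\lambda^2\theta_t=1,\qquad \lambda X_t=c(\lambda),\qquad \lambda\lambda_t=-\beta(\lambda).
\]
With the notation $\vartheta:=\lambda\del_\lambda$ and $D:=\Lambda-\vartheta$, this is an exact solution if
\begin{equation}\label{eq:Psi}
\Psi:=E'(W)+W+icW_y-i\beta DW
\end{equation}
vanishes. Estimates in $\scS$ are understood to hold in every seminorm, and $O(\lambda^\infty)$ means $O(\lambda^n)$ for every $n$.

\begin{proposition}\label{prop:profile}
Let $r>0$. There exist $\lambda_0\in(0,1)$ and smooth functions $W$, $\beta$, $c$ on $(0,\lambda_0]$, with values in $\scS$, $(0,\infty)$, $\R$ respectively, such that the following hold as $\lambda\to0$\textup{:}
\begin{enumerate}[\rm(i)]
\item $c=c_0+O(\lambda)$ and $\beta=\beta_0\lambda^\sigma(1+O(\lambda))$, where
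\[
(\sigma,\beta_0)=\Big(\frac12,\sqrt{\frac{c_0P_0}\kappa}\Big)\ \text{ if }P_0>0,\qquad (\sigma,\beta_0)=\Big(1,\sqrt{\frac{2E_0}\kappa}\Big)\ \text{ if }P_0=0 .
\]
\item $W-\phi=O(\beta)$ and $\vartheta W=O(\beta)$ in $\scS$, and $\supp W(\lambda)\subset[-r/\lambda,r/\lambda]$.
\item $\Psi=O(\lambda^\infty)$ in $\scS$.
\item $M(W)-M^*$, $P(W)-\lambda P_0$ and $E(W)-\lambda^2E_0$ are $O(\lambda^\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} Three identities. Let $A$, $B$, $h$, $c$ be smooth functions of $\lambda$ with values in $\scS_+$, $\scS_-$, $\R$, $\R$. Where $h>0$ we set
\[
\beta:=\sqrt h,\qquad W:=A+\beta B .
\]
Since $\cR W=A-\beta B$, the quantities $E(W)$, $M(W)$, $P(W)$ are polynomials in $h$. For the same reason $E'(W)=G_++\beta G_-$, where $G_\pm\in\scS_\pm$ are polynomials in $A$, $B$, $h$ and the $y$-derivatives and conjugates of $A$, $B$. Moreover,
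\[
\beta DW=\beta DA+Y,\qquad Y:=hDB-\tfrac12(\vartheta h)B\in\scS_- .
\]
Thus $\Psi=\Psi_++\beta\Psi_-$ with
\[
\Psi_+:=G_++A+icA_y-iY\in\scS_+,\qquad \Psi_-:=G_-+B+icB_y-iDA\in\scS_- .
\]
We pair \eqref{eq:Psi} with $iW$, $W_y$ and $\beta DW$, and divide by $\beta$. Using \eqref{eq:euler}, $(E'(W),iW)=(E'(W),W_y)=0$ and $\scS_+\perp\scS_-$, we obtain
\begin{align}
(\Psi_+,iB)+(\Psi_-,iA)&=\tfrac12\vartheta M(W),\label{eq:id1}\\
(\Psi_+,B_y)+(\Psi_-,A_y)&=\tfrac12(1-\vartheta)P(W),\label{eq:id2}\\
(\Psi_+,DA)+(\Psi_-,Y)&=(2-\vartheta)E(W)-\tfrac12\vartheta M(W)+\tfrac c2(1-\vartheta)P(W).\label{eq:id3}
\end{align}
Both sides of each identity are polynomials in $h$ and $\vartheta h$. So the identities hold whatever the sign of $h$, and they hold for formal power series in $\lambda$. Their right-hand sides do not change if $E(W)$, $M(W)$, $P(W)$ are replaced by the defects
\begin{equation}\label{eq:defects}
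E(W)-\lambda^2E_0,\qquad M(W)-M^*,\qquad P(W)-\lambda P_0 .
\end{equation}

\noindent{\bf Step 2.} Formal solution. We construct formal series
\[
A=\phi+\sum_{k\ge1}\lambda^kA_k,\quad B=\sum_{k\ge0}\lambda^kB_k,\quad h=\sum_{k\ge1}\lambda^kh_k,\quad c=\sum_{k\ge0}\lambda^kc_k
\]
for which $\Psi_\pm$ and the defects \eqref{eq:defects} vanish. Here $B_0$ is given by Lemma \ref{lem:L}. Denote the coefficients of $\lambda^k$ in these five series by $\Psi_{\pm,k}$, $e_k$, $m_k$, $p_k$. They vanish for $k=0$, because $\Psi_{+,0}=S'(\phi)$ and $\Psi_{-,0}=LB_0-i\Lambda\phi$.

Let $k\ge1$, and suppose that the unknowns of index less than $k$ have been chosen so that all coefficients of order less than $k$ vanish. Since $h$ has no constant term, $B_k$ does not enter $\Psi_{+,k}$, $e_k$, $m_k$, $p_k$, and these four depend affinely on $(A_k,h_k,c_k)$. More precisely,
\begin{align}
\Psi_{+,k}&=LA_k+c_ki\phi'+h_k\Xi_k+\cdots,\label{eq:k1}\\
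m_k&=2(\phi,A_k)+h_k\|B_0\|_{L^2}^2+\cdots,\label{eq:k2}\\
e_k+\tfrac12m_k+\tfrac{c_0}2p_k&=\tfrac\kappa2h_k+\cdots,\label{eq:k3}
\end{align}
where $\Xi_k\in\scS_+$ and the terms denoted by dots are already determined. In \eqref{eq:k3} we used $S'(\phi)=0$ and
\begin{equation}\label{eq:Sexp}
S(W)=S(A)+\tfrac h2(S''(A)B,B)+O(h^2).
\end{equation}

For every $(h_k,c_k)\in\R^2$, Lemma \ref{lem:L} (i) gives a unique $A_k\in\scS_+$ such that $\Psi_{+,k}=0$. With this choice $e_k$, $m_k$, $p_k$ are affine functions of $(h_k,c_k)$. We now have $\Psi_+=O(\lambda^{k+1})$, $\Psi_-=O(\lambda^k)$ and $Y=O(\lambda)$. Hence \eqref{eq:id3} yields
\begin{equation}\label{eq:relation}
(2-k)e_k-\tfrac k2m_k+\tfrac{c_0}2(1-k)p_k=0\quad\text{for all }(h_k,c_k)\in\R^2 .
\end{equation}

We claim that the affine map $(h_k,c_k)\mapsto(e_k,p_k)$ is bijective. Suppose that an increment $(\delta h,\delta c)$ leaves $e_k$ and $p_k$ unchanged. By \eqref{eq:relation} it leaves $m_k$ unchanged. Then \eqref{eq:k3} and $\kappa>0$ give $\delta h=0$. By \eqref{eq:k1} and \eqref{eq:Lid}, the increment of $A_k$ is $\delta c\,\del_c\phi_{1,c}|_{c=c_0}$. By \eqref{eq:k2}, the increment of $m_k$ is then $\delta c\,\del_cM(\phi_{1,c})|_{c=c_0}$. So \eqref{eq:mass} gives $\delta c=0$, which proves the claim.

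We choose $(h_k,c_k)$ so that $e_k=p_k=0$. Then $m_k=0$ by \eqref{eq:relation}. The terms of order $k$ in \eqref{eq:id1} and \eqref{eq:id2} now give
\[
(\Psi_{-,k},i\phi)=(\Psi_{-,k},\phi')=0
\]
for any choice of $B_k$. Since $\Psi_{-,k}=LB_k+\cdots$, Lemma \ref{lem:L} (i) provides $B_k\in\scS_-$ with $\Psi_{-,k}=0$. This completes the induction.

\noindent{\bf Step 3.} The leading term of $h$. The formal solution satisfies
\[
S(W)=S(\phi)+\tfrac{c_0}2P_0\lambda+E_0\lambda^2 .
\]
Comparing with \eqref{eq:Sexp} we find $h_1=c_0P_0/\kappa$. If $P_0=0$, the choice $h_1=c_1=0$, $A_1=0$ gives $\Psi_{+,1}=0$ and $e_1=p_1=0$. By uniqueness it is the choice made in Step 2. The terms of order $2$ in \eqref{eq:Sexp} then give $h_2=2E_0/\kappa$. In both cases the first nonzero coefficient of $h$ is $\beta_0^2>0$.

\noindent{\bf Step 4.} Summation. By Borel's lemma, which holds for series with coefficients in any Fr\'echet space, there are smooth functions $A$, $B$, $h$, $c$ on $[0,1]$ with the above Taylor series at $0$. For them $\Psi_\pm$ and the defects are $O(\lambda^\infty)$, and $h>0$ for small $\lambda>0$. Finally we multiply $A$ and $B$ by $\chi_0(\lambda y/r)$, where $\chi_0\in C_c^\infty((-1,1))$ is real, even and equal to $1$ near $0$. This changes $A$, $B$, $\vartheta A$, $\vartheta B$ by $O(\lambda^\infty)$ in $\scS$. Since $\lambda=O(\beta)$ and $\vartheta\beta=O(\beta)$, the function $W=A+\beta B$ satisfies (ii), and the other properties follow from Steps 2 and 3.
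\end{proof}

We also need an approximate solution with final value $z_0$. The equation $z_t=-iE'(z)$ determines recursively a formal series $\sum_{k\ge0}t^kz_k$, whose coefficients are smooth and supported in $\supp z_0$. Borel's lemma gives $z\in C^\infty([-1,0],\scS)$ such that
\begin{equation}\label{eq:z}
z(0)=z_0,\quad \supp z(t)\subset\supp z_0,\quad R_z:=z_t+iE'(z)=O(|t|^\infty)\ \text{ in }\scS .
\end{equation}

\section{Construction of blow-up solutions}\label{sec:blowup}

\subsection{An identity for the conserved quantities}
We write
\[
N_f(g):=E'(f+g)-E'(f)-E''(f)g .
\]
Each term of $N_f(g)$ is at least quadratic in $g$ and contains at most one derivative. Hence, for $f$ and $g$ in a bounded subset of $H^1$,
\begin{equation}\label{eq:N}
\|N_f(g)\|_{L^1}\le C\|g\|_{L^2}\|g\|_{H^1}.
\end{equation}

\begin{lemma}\label{lem:identity}
Let $u$ be a solution on an interval $J$, and let $U\in C^1(J,\scS)$. Set $\eta:=u-U$ and $R:=U_t+iE'(U)$. Then for $F\in\{E,M,P\}$ we have
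\[
\frac d{dt}\big[F(U)+(F'(U),\eta)\big]=(F''(U)R,\eta)-(F'(U),iN_U(\eta)).
\]
\end{lemma}

\begin{proof}
Since $u\in C^1(J,H^{-1})$, the left-hand side equals
\[
(F''(U)U_t,\eta)+(F'(U),u_t).
\]
We insert $U_t=R-iE'(U)$ and $u_t=-iE'(U)-iE''(U)\eta-iN_U(\eta)$. For every $f\in\scS$ we have $(F'(f),iE'(f))=0$. Differentiating this at $f=U$ in the direction $\eta$ gives
\[
(F''(U)iE'(U),\eta)+(F'(U),iE''(U)\eta)=0,
\]
first for $\eta\in\scS$ and then for $\eta\in H^1$ by density. These two identities remove all terms except the stated ones.
\end{proof}

\subsection{Uniform estimates backward in time}
Fix $r\in(0,1)$ such that $\supp z_0\subset\{3r\le|x|\le1/r\}$, and take $W$, $\beta$, $c$ from Proposition \ref{prop:profile}. We define
\begin{equation}\label{eq:tau}
\tau(\lambda):=\int_0^\lambda\frac{\ell\,d\ell}{\beta(\ell)}=\frac{\lambda^{2-\sigma}}{(2-\sigma)\beta_0}\,(1+O(\lambda)),
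\end{equation}
and
\[
X_*(t):=0\ \text{ if }P_0>0,\qquad X_*(t):=\frac{c_0}{\beta_0}\log\frac1{|t|}\ \text{ if }P_0=0 .
\]
Given a solution $u$ and a curve $\Gamma(t)=(\lambda(t),\theta(t),X(t))$, we define $V$, $U$, $\eta$, $\eps$ by
\begin{equation}\label{eq:dec}
V:=T_\Gamma W(\lambda),\qquad U:=V+z,\qquad u=U+\eta,\qquad \eta=T_\Gamma\eps ,
\end{equation}
and we set
\[
\mu=(\mu_1,\mu_2,\mu_3):=\big(\lambda^2\theta_t-1,\ \lambda X_t-c(\lambda),\ \lambda\lambda_t+\beta(\lambda)\big).
\]

\begin{proposition}\label{prop:uniform}
There exist $K\ge3$, $t_0<0$ and $C>0$ with the following property. Let $t_1\in(t_0,0)$, put $\lambda_1:=\tau^{-1}(|t_1|)$ and $\Gamma_1:=(\lambda_1,0,X_*(t_1))$, and let $u$ be the solution with
\[
u(t_1)=T_{\Gamma_1}W(\lambda_1)+z(t_1).
\]
Then $u$ exists on $[t_0,t_1]$, and there is a $C^1$ curve $\Gamma$ on this interval such that $|t|/2\le\tau(\lambda)\le2|t|$, $|\mu|\le C\lambda^K$ and
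\begin{equation}\label{eq:uniform}
\|\eps\|_{H^1}\le\lambda^K,\qquad \big|\tau(\lambda)-|t|\big|\le C\lambda|t|,\qquad |X-X_*|\le C|t|^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof the constants $C$ do not depend on $K$, $t_0$ or $t_1$. The number $K$ is fixed in Step 5, and $|t_0|$ is taken small depending on $K$.

\noindent{\bf Step 1.} Modulation. We work in the open set of $(t,\Gamma)$ such that $u$ exists at time $t$ and
\begin{equation}\label{eq:boot}
\|\eps\|_{H^1}<\lambda^K,\qquad \tfrac12|t|<\tau(\lambda)<2|t|,\qquad |X-X_*(t)|<r ,
\end{equation}
and we consider $t\in[t_0,t_1]$. There $\lambda$ is comparable to $|t|^{1/(2-\sigma)}$, so
\[
|t|\le C\lambda,\qquad \lambda\le C\beta .
\]
In particular $\Psi$, $R_z$ and the defects \eqref{eq:defects} are at most $\lambda^{3K}$, in each of the finitely many norms used below, once $|t_0|$ is small. Also $V$ is supported in $[X-r,X+r]$, which is disjoint from $\supp z_0$. Therefore $U_t+iE'(U)=R_V+R_z$, where by \eqref{eq:Psi}
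\begin{equation}\label{eq:RV}
R_V:=V_t+iE'(V)=\lambda^{-2}T_\Gamma Q,\qquad Q:=i\Psi+\mu_1iW-\mu_2W_y-\mu_3DW .
\end{equation}
The function $\widetilde U:=T_\Gamma^{-1}U=W+T_\Gamma^{-1}z$ is bounded in $H^1$. The equation for $\eps$ is
\[
\lambda^2\eps_t=-\mu_1i(W+\eps)+\mu_2(W+\eps)_y+\mu_3(DW+\Lambda\eps)+Z,
\]
where
\[
Z:=-i\big(E'(\widetilde U+\eps)-E'(\widetilde U)\big)-i\eps+c\eps_y-\beta\Lambda\eps-i\Psi-\lambda^2T_\Gamma^{-1}R_z .
\]
We require $\eps_t$ to be orthogonal to $i\phi$, $\phi'$ and $\Lambda\phi$. This is a linear system for $\mu$. Up to the sign of one column, its matrix is the Gram matrix of these three functions plus $O(\beta)$, so it has a bounded inverse. The pairings of $Z$ with the three functions are $O(\lambda^K)$. Hence the requirement is an ordinary differential equation for $\Gamma$ with a continuous right-hand side, and along its solutions
\begin{equation}\label{eq:mu}
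|\mu|\le C\lambda^K .
\end{equation}
We solve it backward from $\Gamma(t_1)=\Gamma_1$, on a maximal interval $J\subset[t_0,t_1]$ on which \eqref{eq:boot} holds. Since $\eps(t_1)=0$, we have
\begin{equation}\label{eq:orth}
(\eps,i\phi)=(\eps,\phi')=(\eps,\Lambda\phi)=0\quad\text{on }J .
\end{equation}
On $J$ the functions $\|u\|_{H^1}$ and $|\Gamma_t|$ are bounded, so $u$ and $\Gamma$ extend to the left endpoint of $J$. To show that $J=[t_0,t_1]$, it thus suffices to improve the three bounds in \eqref{eq:boot}.

\noindent{\bf Step 2.} The parameters. By \eqref{eq:mu} and $K\ge3$,
\begin{equation}\label{eq:mono}
\frac\beta2\le-\lambda\lambda_t\le2\beta,\qquad \frac d{dt}\tau(\lambda)=-1+O(\lambda),\qquad X_t=\frac{c_0}\lambda+O(1).
\end{equation}
So $\lambda$ is decreasing, and integration over $[t,t_1]$ gives the second estimate in \eqref{eq:uniform}. If $P_0>0$, then $|X_t|\le C|t|^{-2/3}$. If $P_0=0$, then $\lambda=\beta_0|t|(1+O(|t|))$ by \eqref{eq:tau}, and hence $(X-X_*)_t=O(1)$. In both cases we obtain the third estimate in \eqref{eq:uniform}. This improves the last two bounds in \eqref{eq:boot}.

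\noindent{\bf Step 3.} The direction $L\Lambda\phi$. We apply Lemma \ref{lem:identity} with $V$ in place of $U$, for $F=M$ and $F=P$. The functions $F'(V)$ and $F''(V)R_V$ are supported in $[X-r,X+r]$, and $u-V=\eta$ near this interval. By \eqref{eq:RV}, \eqref{eq:mu} and \eqref{eq:N}, we get
\[
\Big|\frac d{dt}\big[M(W)+2(W,\eps)\big]\Big|\le C\lambda^{2K-2},\qquad
\Big|\frac d{dt}\,\frac{P(W)+2(iW_y,\eps)}\lambda\Big|\le C\lambda^{2K-3}.
\]
We integrate over $[t,t_1]$, using $\eps(t_1)=0$, the monotonicity of $\lambda$, the bound $|t|\le C\lambda$, and Proposition \ref{prop:profile} (iv). This gives
\[
|(W,\eps)|+|(iW_y,\eps)|\le C\lambda^{2K-1}.
\]
Since $W-\phi=O(\beta)$, it follows from \eqref{eq:Lid} that
\begin{equation}\label{eq:neg}
|(L\Lambda\phi,\eps)|\le C\beta\lambda^K .
\end{equation}

\noindent{\bf Step 4.} The energy estimate. Let $S_\lambda:=E+\frac1{2\lambda^2}M+\frac{c_0}{2\lambda}P$, so that $S_\lambda(T_\Gamma f)=\lambda^{-2}S(f)$. We define
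\[
H(t):=S_\lambda(u)-S_\lambda(U)-(S_\lambda'(U),\eta),\qquad\lambda=\lambda(t).
\]
We differentiate $H$ by means of Lemma \ref{lem:identity} and the conservation of $E(u)$, $M(u)$ and $P(u)$. Since $V$ and $z$ have disjoint supports, the result is
\begin{align*}
\frac{dH}{dt}={}&\lambda^{-4}\Big\{(\beta-\mu_3)\Big(M(\eps)+\frac{c_0}2P(\eps)\Big)-(S''(W)Q,\eps)+(S'(W),iN_W(\eps))\Big\}\\
&-(S_\lambda''(z)R_z,\eta)+(S_\lambda'(z),iN_z(\eta)).
\end{align*}
Each of the three terms in braces is bounded by $C\beta\lambda^{2K}$. For the first this follows from \eqref{eq:boot} and \eqref{eq:mu}. For the second, $Li\phi=L\phi'=0$ and Proposition \ref{prop:profile} (ii) give
\[
S''(W)Q=-\mu_3L\Lambda\phi+O(\beta\lambda^K)\quad\text{in }L^2,
\]
and we use \eqref{eq:mu} and \eqref{eq:neg}. For the third we use \eqref{eq:N} and the bound $\|S'(W)\|_{L^\infty}\le C\beta$, which follows from $S'(\phi)=0$.

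For the two terms containing $z$, we note that $\|\eta\|_{L^2}\le\lambda^K$ and $\|\eta\|_{H^1}\le\lambda^{K-1}$. By \eqref{eq:z} and \eqref{eq:N} these terms are bounded by $C\lambda^{-2}\lambda^{2K-1}\le C\beta\lambda^{2K-4}$. Altogether, using \eqref{eq:mono},
\[
\Big|\frac{dH}{dt}\Big|\le C\beta\lambda^{2K-4}\le-C\lambda^{2K-3}\lambda_t .
\]
Since $H(t_1)=0$, integration gives
\begin{equation}\label{eq:H}
\lambda^2|H|\le\frac CK\,\lambda^{2K}.
\end{equation}

\noindent{\bf Step 5.} Coercivity. By Taylor's formula,
\[
\lambda^2H=\int_0^1(1-s)\big(S''(W+s\eps+T_\Gamma^{-1}z)\eps,\eps\big)\,ds .
\]
Here $\|W+s\eps-\phi\|_{H^1}\le C\beta$ and $\|T_\Gamma^{-1}z\|_{W^{1,\infty}}\le C\lambda^{1/2}$. The operator $S''(f)-L_0$ is of first order, and its coefficients are polynomials in $f$, $f_y$ and their conjugates, of degree at most one in the derivatives. The terms containing $f_y$ do not differentiate $\eps$. Hence
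\[
\big|\lambda^2H-\tfrac12(L\eps,\eps)\big|\le C\lambda^{1/2}\|\eps\|_{H^1}^2 .
\]
By Lemma \ref{lem:L} (iii), \eqref{eq:orth}, \eqref{eq:neg} and \eqref{eq:H}, we conclude that
\[
\|\eps\|_{H^1}^2\le C\Big(\frac1K+\beta^2\Big)\lambda^{2K}.
\]
As $C$ is independent of $K$, we can fix $K$ large and then $|t_0|$ small so that the right-hand side is at most $\frac14\lambda^{2K}$. This improves the first bound in \eqref{eq:boot}, and completes the proof.
\end{proof}

\subsection{Proofs of the blow-up theorems}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Let $t_n\uparrow0$, and let $u_n$, $\Gamma_n$ be given by Proposition \ref{prop:uniform} with $t_1=t_n$. Subtracting a multiple of $2\pi$ from $\theta_n$, we may assume $\theta_n(t_0)\in[0,2\pi)$. On each compact subinterval of $[t_0,0)$, the solutions $u_n$ are bounded in $H^1$, the curves $\Gamma_n$ are bounded in $C^1$, and $\lambda_n$ is bounded away from $0$. Along a subsequence, $u_n(t_0)$ converges weakly in $H^1$ and $\Gamma_n\to\Gamma$ locally uniformly on $[t_0,0)$.

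By Lemma \ref{lem:weak} there is a solution $u$ on $[t_0,0)$ such that $u_n(t)\wto u(t)$ in $H^1$ for each $t$. By weak lower semicontinuity of the norm, the decomposition \eqref{eq:dec} of $u$ along $\Gamma$ satisfies \eqref{eq:uniform}. The asymptotics of $\lambda$ and $X$ follow from \eqref{eq:uniform} and \eqref{eq:tau}. Since $W\to\phi$, $\eps\to0$ and $z(t)\to z_0$ in $H^1$, we obtain \eqref{eq:conv}.

Finally, let $F$ be one of $E$, $M$, $P$. By scaling, the boundedness of $\widetilde U$ in $H^1$, and the disjointness of the supports,
\[
F(u)=F(U)+O(\lambda^{K-2})=F(V)+F(z)+O(\lambda^{K-2}).
\]
Letting $t\uparrow0$ and using Proposition \ref{prop:profile} (iv), we obtain \eqref{eq:values}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If none of (i)--(iii) holds, Theorem \ref{thm:H} shows that every solution with the given conserved quantities is global and bounded. In cases (ii) and (iii) we apply Theorem \ref{thm:blowup} with $z_0=0$ and $(E_0,P_0)=(e,p)$. In case (i) we take a real function $g\in C_c^\infty(\R\setminus\{0\})$ with $M(g)=m-M^*$, and set $z_0:=e^{i\nu x}g$. Then $P(z_0)=-\nu(m-M^*)$, so $P_0:=p-P(z_0)$ is positive for large $\nu$. We apply Theorem \ref{thm:blowup} with this $P_0$ and with $E_0:=e-E(z_0)$.
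\end{proof}

\section{Global existence at the threshold in the defocusing case}\label{sec:global}

In this section $-3/16<b<0$, so that $0<\gamma<1$ and $M^*=4\pi\gamma^{-3/2}$. Let $u$ be a nonzero solution, with conserved quantities $E$, $M$, $P$. We use the gauge transformation of \cite{HO92} and the densities
\[
v:=\exp\Big(\frac i4\int_{-\infty}^x|u|^2dy\Big)u,\quad \rho:=|u|^2,\quad j:=\im(\overline uu_x),\quad q:=\im(\overline vv_x)=j+\frac14\rho^2 .
\]
Then
\begin{equation}\label{eq:EP}
E=\frac12\int|v_x|^2-\frac\gamma{32}\int\rho^3,\qquad P=-\int q+\frac14\int\rho^2 ,
\end{equation}
and a direct computation from \eqref{eq:main} gives the local conservation laws
\begin{equation}\label{eq:local}
\rho_t+2q_x=0,\qquad j_t+\del_x\Big(2|v_x|^2-\frac\gamma8\rho^3-\frac12\rho_{xx}\Big)=0 .
\end{equation}
They hold in the sense of distributions for $H^1(\R)$-solutions. To see this, one mollifies in $x$ and uses that $iu_t+u_{xx}$ is continuous in time with values in $L^2$.

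\subsection{The shape of a large solution}
We fix a time and write $f:=|v|$. Let $x_0$ be a maximum point of $f$, and set
\[
a:=f(x_0),\qquad \xi:=\frac\gamma8a^2,\qquad w:=e^{-i\xi x}v,\qquad \tilde q:=\im(\overline ww_x)=q-\xi\rho .
\]
For $0\le s\le a$ we define
\[
g(s):=\frac{\sqrt\gamma}4s\sqrt{a^2-s^2},\qquad G(s):=\int_0^s\ell\,g(\ell)\,d\ell ,
\]
and we put
\[
\cD:=w_x+\sgn(x-x_0)\,g(f)\,w .
\]
The next lemma comes from completing a square. This classical device is in the spirit of Sz.-Nagy's proof \cite{SzN41} of the sharp one-dimensional interpolation inequalities.

\begin{lemma}\label{lem:square}
We have $\|\cD\|_{L^2}^2=2E+2\xi P+\xi^2(M-M^*)$.
\end{lemma}

\begin{proof}
Expanding the square gives
\begin{equation}\label{eq:square}
|\cD|^2=|w_x|^2+f^2g(f)^2+2\sgn(x-x_0)\,\del_xG(f).
\end{equation}
Since $f^2g(f)^2=\frac\xi2\rho^2-\frac\gamma{16}\rho^3$, it follows from \eqref{eq:EP} that the first two terms on the right integrate to $2E+2\xi P+\xi^2M$. The last term integrates to $-4G(a)=-\frac{\pi\sqrt\gamma}{16}a^4=-\xi^2M^*$.
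\end{proof}

\begin{lemma}\label{lem:shape}
Assume $M=M^*$, and let $\Omega:=\{x:|x-x_0|\ge\xi^{-1/3}\}$. There are constants $C$ and $\xi_1\ge1$, depending only on $b$, $E$, $P$, such that if $\xi\ge\xi_1$ then
\begin{gather}
\|\tilde q\|_{L^1}\le C\xi^{1/2},\qquad \int_\Omega\big(|w_x|^2+\xi\rho^2+\rho^3\big)\le C\xi,\label{eq:outer}\\
\int_{\R\setminus\Omega}\rho\ge\frac\gamma4M^*,\label{eq:lower}\\
\int_{|x-x_0|\le r}\rho\le\gamma M^*+C\big(r^{1/2}+\xi^{-1/2}\big)\quad\text{for all }r>0 .\label{eq:upper}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{lem:square} gives $\|\cD\|_{L^2}^2\le C\xi$. Since $\tilde q=\im(\overline w\cD)$, the first estimate in \eqref{eq:outer} follows.

Choose $x_1\in(x_0,x_0+\xi^{-1/3})$ with $\rho(x_1)\le M^*\xi^{1/3}$. Then $G(f(x_1))\le Caf(x_1)^3\le C\xi$. We integrate \eqref{eq:square} over $(x_1,\infty)$, and argue in the same way to the left of $x_0$. This gives
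\[
\int_\Omega\big(|w_x|^2+f^2g(f)^2\big)\le C\xi .
\]
It follows that $\rho\le2\|w\|_{L^2}\|w_x\|_{L^2(\Omega)}\le C\xi^{1/2}$ on $\Omega$. For large $\xi$ we thus have $\rho\le a^2/2$ on $\Omega$, and hence $f^2g(f)^2\ge\frac\xi4\rho^2$ there. Since $\rho^3\le C\xi\rho^2$, this proves \eqref{eq:outer}.

By \eqref{eq:EP} and \eqref{eq:outer} we have $\int\rho^2=4\xi M^*+O(\xi^{1/2})$, that is,
\begin{equation}\label{eq:L4}
a^{-2}\int\rho^2=\frac\gamma2M^*+O(\xi^{-1/2}).
\end{equation}
Since $\rho\ge a^{-2}\rho^2$ and $\int_\Omega\rho^2\le C$, we obtain \eqref{eq:lower} for large $\xi$.

To prove \eqref{eq:upper} we write
\[
\rho=a^{-2}\rho^2+\frac4{\sqrt\gamma\,a^2}\,fg(f)\sqrt{a^2-f^2}.
\]
The first term is estimated by \eqref{eq:L4}. For $x>x_0$ we have $\re(\overline w\cD)=ff_x+f^2g(f)$, so $fg(f)\le|\cD|-f_x$ almost everywhere. Hence the integral of the second term over $(x_0,x_0+r)$ is at most
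\[
\frac4{\sqrt\gamma}\Big(\frac{r^{1/2}}a\|\cD\|_{L^2}+\frac1{a^2}\int_0^a\sqrt{a^2-s^2}\,ds\Big)\le Cr^{1/2}+\frac\pi{\sqrt\gamma}.
\]
The same bound holds on $(x_0-r,x_0)$. Since $\pi/\sqrt\gamma=\gamma M^*/4$, we obtain \eqref{eq:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}
By Theorem \ref{thm:H} and time reversal, it is enough to consider $M=M^*$ and $t\ge0$. By \eqref{eq:EP} we have $\|u(t)\|_{H^1}\le C(1+\xi(t))$. So it suffices to bound the continuous function $\xi(t)=\frac\gamma8\|u(t)\|_{L^\infty}^2$.

\noindent{\bf Step 1.} A cutoff which removes the concentrated part. Let $r>0$. Take $\psi\in C_c^\infty(\R)$ with $\mathbf 1_{[-r,r]}\le\psi\le\mathbf 1_{[-2r,2r]}$. Take a smooth function $\Theta:\R\to[0,1]$ which equals $1$ on $(-\infty,\frac\gamma{16}M^*]$ and $0$ on $[\frac\gamma8M^*,\infty)$. We define
\[
\chi:=\Theta(\psi*\rho),\qquad M_\chi(t):=\int\chi\rho\,dx,\qquad J_\chi(t):=\int\chi j\,dx .
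\]
By \eqref{eq:local}, $M_\chi$ and $J_\chi$ are $C^1$ functions of $t$.

Consider a time at which $\xi\ge\xi_1$ and $2\xi^{-1/3}\le r$. On $\R\setminus\Omega$ we have $\psi*\rho\ge\frac\gamma4M^*$ by \eqref{eq:lower}, so $\chi$ and its derivatives vanish there. If $|x-x_0|\ge3r$, then \eqref{eq:outer} gives
\[
\psi*\rho(x)\le(4r)^{1/2}\|\rho\|_{L^2(\Omega)}\le Cr^{1/2},
\]
with $C$ independent of $r$. We fix $r$ so small that this forces $\chi(x)=1$, and that \eqref{eq:upper}, applied with radius $3r$, gives
\begin{equation}\label{eq:Mchi}
M_\chi\ge M^*-\int_{|x-x_0|\le3r}\rho\ge\frac{1-\gamma}2M^*>0
\end{equation}
for all large $\xi$. This is where the assumption $b<0$ is used. From now on constants may depend on $r$, and we consider times at which $\xi\ge\xi_2$, for a large constant $\xi_2>\xi(0)$.

\noindent{\bf Step 2.} The frequency of the remaining part. The $x$-derivatives of $\chi$ are bounded uniformly in time. By \eqref{eq:local} and \eqref{eq:outer},
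\[
\dot\chi:=\chi_t+2\xi\chi_x=-2\Theta'(\psi*\rho)\,(\psi'*\tilde q)\quad\text{satisfies}\quad\|\dot\chi\|_{L^\infty}\le C\xi^{1/2}.
\]
We have $j-\xi\rho=\tilde q-\frac14\rho^2$ and $2|v_x|^2-2\xi j-2\xi\tilde q=2|w_x|^2+\frac\xi2\rho^2$. Hence \eqref{eq:local} gives
\begin{align*}
J_\chi-\xi M_\chi&=\int\chi\Big(\tilde q-\frac14\rho^2\Big),\\
M_\chi'&=\int\big(\dot\chi\rho+2\chi_x\tilde q\big),\\
J_\chi'-\xi M_\chi'&=\int\Big\{\dot\chi\Big(\tilde q-\frac14\rho^2\Big)+\chi_x\Big(2|w_x|^2+\frac\xi2\rho^2-\frac\gamma8\rho^3\Big)-\frac12\chi_{xxx}\rho\Big\}.
\end{align*}
Note that $\xi(t)$ is never differentiated. All the integrands vanish outside $\Omega$, so \eqref{eq:outer} yields
\[
|J_\chi-\xi M_\chi|+|M_\chi'|\le C\xi^{1/2},\qquad |J_\chi'-\xi M_\chi'|\le C\xi .
\]
Let $\zeta:=J_\chi/M_\chi$. By \eqref{eq:Mchi} we have $|\zeta-\xi|\le C\xi^{1/2}$, so $\xi/2\le\zeta\le2\xi$ if $\xi_2$ is large. Moreover,
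\[
|\zeta'|=\frac{|J_\chi'-\xi M_\chi'+(\xi-\zeta)M_\chi'|}{M_\chi}\le C\xi\le C\zeta .
\]

\noindent{\bf Step 3.} Conclusion. Suppose that $\xi(t)>\xi_2$ at some $t>0$, and let $t'\in(0,t)$ be the last earlier time at which $\xi=\xi_2$. Gronwall's inequality on $[t',t]$ gives
\[
\xi(t)\le2\zeta(t)\le2\zeta(t')e^{C(t-t')}\le4\xi_2e^{Ct}.
\]
Thus $\|u(t)\|_{H^1}\le Ce^{Ct}$ as long as the solution exists, and it is global by Theorem \ref{thm:lwp}. \qed

\begin{thebibliography}{99}

\bibitem{BLP23} H. Bahouri, T. M. Leslie, G. Perelman, $H^s$ bounds for the derivative nonlinear Schr\"odinger equation, arXiv:2107.12297.

\bibitem{BP22} H. Bahouri, G. Perelman, Global well-posedness for the derivative nonlinear Schr\"odinger equation, Invent. Math. {\bf 229} (2022), 639--688.

\bibitem{BW97} J. Bourgain, W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 25} (1997), 197--215.

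\bibitem{C03} T. Cazenave, {\it Semilinear Schr\"odinger Equations}, Courant Lecture Notes in Math. {\bf 10}, Amer. Math. Soc., 2003.

\bibitem{FH22} N. Fukaya, M. Hayashi, Instability of degenerate solitons for nonlinear Schr\"odinger equations with derivative, Nonlinear Anal. {\bf 222} (2022), 112954; arXiv:2102.13014.

\bibitem{FHI17} N. Fukaya, M. Hayashi, T. Inui, A sufficient condition for global existence of solutions to a generalized derivative nonlinear Schr\"odinger equation, Anal. PDE {\bf 10} (2017), 1149--1167.

\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume, M. Vi\c san, Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$, arXiv:2204.12548.

\bibitem{H21} M. Hayashi, Potential well theory for the derivative nonlinear Schr\"odinger equation, Anal. PDE {\bf 14} (2021), 909--944; arXiv:2011.08066.

\bibitem{HO92} N. Hayashi, T. Ozawa, On the derivative nonlinear Schr\"odinger equation, Phys. D {\bf 55} (1992), 14--36.

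\bibitem{HO94} N. Hayashi, T. Ozawa, Finite energy solutions of nonlinear Schr\"odinger equations of derivative type, SIAM J. Math. Anal. {\bf 25} (1994), 1488--1503.

\bibitem{K23} T. Kim, The stability of degenerate solitons for derivative nonlinear Schr\"odinger equations, arXiv:2305.03858.

\bibitem{KLR13} J. Krieger, E. Lenzmann, P. Rapha\"el, Nondispersive solutions to the $L^2$-critical half-wave equation, Arch. Ration. Mech. Anal. {\bf 209} (2013), 61--129.

\bibitem{LMR16} S. Le Coz, Y. Martel, P. Rapha\"el, Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, Rev. Mat. Iberoam. {\bf 32} (2016), 795--833.

\bibitem{MMR15} Y. Martel, F. Merle, P. Rapha\"el, Blow up for the critical gKdV equation. II: Minimal mass dynamics, J. Eur. Math. Soc. {\bf 17} (2015), 1855--1925.

\bibitem{MP17} Y. Martel, D. Pilod, Construction of a minimal mass blow up solution of the modified Benjamin--Ono equation, Math. Ann. {\bf 369} (2017), 153--245.

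\bibitem{M90} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. {\bf 129} (1990), 223--240.

\bibitem{M93} F. Merle, Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power, Duke Math. J. {\bf 69} (1993), 427--454.

\bibitem{N20} C. Ning, Instability of solitary wave solutions for the nonlinear Schr\"odinger equation of derivative type in degenerate case, Nonlinear Anal. {\bf 192} (2020), 111665.

\bibitem{O14} M. Ohta, Instability of solitary waves for nonlinear Schr\"odinger equations of derivative type, SUT J. Math. {\bf 50} (2014), 399--415.

\bibitem{Oz96} T. Ozawa, On the nonlinear Schr\"odinger equations of derivative type, Indiana Univ. Math. J. {\bf 45} (1996), 137--163.

\bibitem{RS11} P. Rapha\"el, J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. {\bf 24} (2011), 471--546.

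\bibitem{SzN41} B. Sz.-Nagy, \"Uber Integralungleichungen zwischen einer Funktion und ihrer Ableitung, Acta Sci. Math. (Szeged) {\bf 10} (1941), 64--74.

\bibitem{Tan04} S. B. Tan, Blow-up solutions for mixed nonlinear Schr\"odinger equations, Acta Math. Sin. {\bf 20} (2004), 115--124.

\bibitem{Wu13} Y. Wu, Global well-posedness for the nonlinear Schr\"odinger equation with derivative in energy space, Anal. PDE {\bf 6} (2013), 1989--2002.

\bibitem{Wu15} Y. Wu, Global well-posedness on the derivative nonlinear Schr\"odinger equation, Anal. PDE {\bf 8} (2015), 1101--1112.

\end{thebibliography}
\end{document}
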